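\documentclass[11pt]{IEEEtran}\onecolumn
\usepackage{amsmath,amssymb,amsthm,algorithm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{sigmodel}[theorem]{Model}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\renewcommand\thetheorem{\arabic{section}.\arabic{theorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\FI}{\mathcal{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Exact Limits of Online Matrix Completion and Online Robust PCA for a Drifting Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
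\maketitle

\begin{abstract}
This work determines how accurately a subspace that changes at every time can be tracked from noisy frames with missing entries and outliers. Most guarantees for online matrix completion (MC) and online robust PCA (RPCA) are sufficient conditions for a particular algorithm. We find the smallest error achievable by \emph{any} algorithm with $o(n^2)$ bits of memory, including its exact constant. Here the frame length $n$ tends to infinity, the rank $r$ is fixed, the drift is Gaussian and autoregressive, and the missing and corrupted entries are random. The optimal error is given by a scalar differential equation for each direction, in which missing entries, outliers and noise enter through one number $s$. It is attained by Oja's rule, applied after an entrywise transformation, in $O(nr)$ time per frame. The matching lower bound is unconditional and allows unlimited computation.

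It follows that a direction drifting at speed $\gamma$ can be tracked with subquadratic memory if and only if $\gamma<s^2/2$. For rank one, we show that the threshold with unlimited memory is $\gamma=s^2$, and that a polynomial-time algorithm storing $O(n)$ frames reaches it. Thus subquadratic memory costs exactly a factor of two in the tolerable drift speed.
\end{abstract}

\section{Introduction}
Many data streams lie close to a low-dimensional subspace. Principal components analysis (PCA) finds this subspace from complete and clean data. The task is called matrix completion (MC) when some entries are missing, and robust PCA (RPCA) when some are grossly corrupted. In applications such as video analytics, frames arrive one at a time, the subspace keeps moving, and there is no room to store the past. An online algorithm must work from a short summary of what it has seen.

Lois and Vaswani \cite{LV} gave one of the first correctness results for online MC and online RPCA. They singled out low storage as a main advantage over batch methods. They assumed a piecewise constant subspace, pointing out that one which changes at every time cannot be estimated from its single sample, and they left noisy data for later work. Two questions follow. When the subspace does change at every time, what is the best that an online algorithm can do? And what does it lose by not storing the frames? We answer both in the high-dimensional spiked model.

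\subsection{Problem Definition}
At time $t=1,2,\dots$ we observe a diagonal $0/1$ matrix $D_t$, which marks the available entries, and the frame
\begin{equation}\label{obs}
m_t=D_t(\ell_t+x_t+w_t)\in\R^n .
\end{equation}
The vector $\ell_t$ lies in the range of an $n\times r$ matrix $P_t$ with orthonormal columns, $x_t$ is the outlier vector, and $w_t$ is dense noise. Online MC is the case $x_t=0$, and online RPCA is the case $D_t=I$. On receiving $m_t$, the algorithm outputs an estimate $\hat\ell_t$ and an $n\times r$ matrix $\hat P_t$ with orthonormal columns. The errors are $\E\|\hat\ell_t-\ell_t\|^2$ and
\[
\SE_t:=\|(I-\hat P_t\hat P_t')P_t\|_F^2\in[0,r].
\]

\subsection{Related Work}
The guarantee of \cite{LV} was improved in \cite{NDV,NV}, which obtain nearly optimal tracking delay and allow small changes at each time. Local convergence of GROUSE is proved in \cite{BW}; see \cite{BCL} for a survey. These are upper bounds for specific algorithms.

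The closest earlier work is by Wang, Eldar and Lu \cite{WEL}. They derive differential equations for Oja's rule \cite{Oja}, GROUSE and PETRELS with missing entries, in the scaling used here, for a fixed subspace. Optimizing such equations over a family of update rules goes back to the physics literature \cite{KC,VR}. Entrywise transformation by the score function is from \cite{LKZ,PWBM}. Our upper bound combines these ideas. Our main contribution is the converse.

Among lower bounds, \cite{BJSY} gives the minimax order of the error for PCA with drift, and \cite{CMW} gives exact bounds for the class of first-order methods. The memory lower bounds of \cite{Raz,SSV,DH} concern a fixed parameter and do not identify the exact risk. Without a memory constraint, exact limits for a broad class of low-rank models in Gaussian noise are in \cite{Reeves}, and a detection threshold for drifting communities is predicted in \cite{GZCMP}. Our second algorithm uses the self-avoiding path sums of \cite{HS}.

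\subsection{Contributions}
Theorem \ref{main} gives the optimal subspace error and the optimal frame error over all algorithms with subquadratic memory. To our knowledge, it is the first exact characterization of the optimal error for subspace tracking under a memory constraint. In this model, no algorithm that keeps $o(n/\log n)$ frames at $O(\log n)$ bits per entry improves asymptotically on a simple $O(nr)$ update, however much it computes. Theorem \ref{batch} finds the threshold without the constraint. It also shows that the memory allowance in Theorem \ref{main} is the largest possible, up to a logarithm.

\subsection{Notation}
A prime denotes transpose, $\|\cdot\|$ is the Euclidean or operator norm, and $\circ$ is the entrywise product. For an $n\times r$ matrix $M$, $\N(M,V)$ is the law of $M+\Xi V^{1/2}$, where $\Xi$ is standard Gaussian. We write $W_2$ for the quadratic Wasserstein distance and $\KL$ for relative entropy. The \emph{relative score} of $\nu$ with respect to $\mu$ is $\nabla\log(d\nu/d\mu)$, and $J(\nu\|\mu)$ is its mean squared norm under $\nu$. Limits, including $o(\cdot)$ and $o_P(\cdot)$, are as $n\to\infty$ with all other parameters fixed. Constants $C$ depend only on the model parameters unless stated otherwise.

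\subsection{Organization}
Section \ref{sec:res} gives the models and results, and Section \ref{sec:disc} discusses them. Section \ref{sec:alg} describes the algorithms and the key insight. Section \ref{sec:pre} collects preliminaries. Theorem \ref{main} is proved in Sections \ref{sec:pf} and \ref{sec:lems} and Appendix \ref{app:oja}. Theorem \ref{batch} is proved in Section \ref{sec:batch}. Section \ref{sec:conc} concludes.

\section{Assumptions and Main Results}\label{sec:res}
\subsection{Model on $\ell_t$}
\begin{sigmodel}\label{m1}
Fix $r$, $\gamma>0$ and $\Lambda=\diag(\lambda_1,\dots,\lambda_r)\succ0$. Let $U_0,G_1,G_2,\dots$ be independent standard Gaussian $n\times r$ matrices and let $a_t\sim\N(0,\Lambda)$ be independent. With $\rho=e^{-\gamma/n}$,
\[
U_t=\rho U_{t-1}+\sqrt{1-\rho^2}\,G_t,\qquad \ell_t=U_ta_t/\sqrt n,\qquad P_t=U_t(U_t'U_t)^{-1/2}.
\]
An initial estimate $\hat U_0$ of quality $q_0\in(0,1]$ is given. This means that $\hat U_0$ has i.i.d.\ $\N(0,q_0)$ entries and that $U_0$ given $\hat U_0$ has law $\N(\hat U_0,(1-q_0)I)$.
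\end{sigmodel}
Each direction turns by a squared angle of about $2\gamma/n$ per frame. The case $q_0=1$ is exact knowledge of the initial subspace.

\subsection{Model on the missing entries and the outliers}
\begin{sigmodel}\label{m2}
The diagonal entries of $D_t$ are i.i.d.\ Bernoulli$(p)$, with $p\in(0,1]$. The entries of $w_t$ are i.i.d.\ $\N(0,\sigma^2)$, with $\sigma>0$. The entries of $x_t$ are i.i.d.\ from an arbitrary fixed law. All of these are independent of each other, over time, and of Model \ref{m1}.
\end{sigmodel}
The outlier law typically has an atom at zero. It need not be symmetric or have any moments. Let $f$ be the density of an entry $z$ of $x_t+w_t$, and define
\[
\varphi:=-f'/f,\qquad \FI:=\E\varphi(z)^2\in(0,\sigma^{-2}],\qquad s_k:=p\,\FI\,\lambda_k .
\]
On the functions $f$ and $\varphi$, a prime denotes the derivative.

\subsection{Model on the algorithm}
\begin{sigmodel}\label{m3}
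An algorithm with $B$ bits of memory keeps a state $\mathcal S_t\in\{0,1\}^B$. The state $\mathcal S_t$ and the outputs at time $t$ are obtained as follows: $\mathcal S_t$ and $\hat\ell_t$ are arbitrary functions of $(t,\mathcal S_{t-1},m_t,D_t)$, and $\hat P_t$ is an arbitrary function of $(t,\mathcal S_t)$. All these functions may also use the model parameters, $\hat U_0$ and an unlimited random seed, at no cost.
\end{sigmodel}

\subsection{Main Result for Subquadratic Memory}
Let $q_k(\tau)$ solve
\begin{equation}\label{ode}
\dot q_k=F_k(q_k):=\frac{s_k^2\,q_k(1-q_k)^2}{1+s_kq_k}-2\gamma q_k,\qquad q_k(0)=q_0,
\end{equation}
and for $q=(q_1,\dots,q_r)$ put
\[
\mathcal E_{\rm sub}(q):=\sum_{k=1}^r(1-q_k),\qquad
\mathcal E_{\rm fr}(q):=\sum_{k=1}^r\lambda_k\Big(1-\frac{s_kq_k^2}{1+s_kq_k}\Big).
\]

\begin{theorem}\label{main}
Assume Models \ref{m1} and \ref{m2}. Fix $\tau>0$ and let $t=\lfloor\tau n\rfloor$.
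\begin{enumerate}
\item Every algorithm with $o(n^2)$ bits of memory satisfies
\[
\SE_t\ge\mathcal E_{\rm sub}(q(\tau))-o_P(1),\qquad
\E\|\hat\ell_t-\ell_t\|^2\ge\mathcal E_{\rm fr}(q(\tau))-o(1).
\]
\item Algorithm \ref{alg}, which uses $O(nr\log n)$ bits, attains both bounds with equality.
\end{enumerate}
\end{theorem}

The following corollary gives the steady state in closed form.
\begin{corollary}\label{cor}
As $\tau\to\infty$, $1-q_k(\tau)$ converges to
\[
e_k:=\min\Big\{1,\ \frac{\sqrt{\gamma^2+2\gamma(1+s_k)}-\gamma}{s_k}\Big\},
\]
and $e_k<1$ if and only if $\gamma<s_k^2/2$. Moreover, along any sequence of times with $t/n\to\infty$, every algorithm with $o(n^2)$ bits of memory has $\SE_t\ge\sum_ke_k-o_P(1)$.
\end{corollary}

\subsection{Main Result for Unlimited Memory}
\begin{theorem}\label{batch}
Assume Models \ref{m1} and \ref{m2} with $r=1$, and write $s=s_1$ and $t=\lfloor\tau n\rfloor$.
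\begin{enumerate}
\item If $\gamma<s^2$, there are $c>0$ and a polynomial-time algorithm storing $O(n^2)$ numbers such that $\limsup_n\E\,\SE_t\le1-c$ for every $\tau>0$.
\item If $\gamma>s^2$, then every algorithm, whatever its memory, has $\liminf_n\E\,\SE_t\to1$ as $\tau\to\infty$.
\end{enumerate}
\end{theorem}
For $s^2/2\le\gamma<s^2$, therefore, every algorithm with subquadratic memory eventually loses the subspace completely, even if it starts from the exact one. An algorithm that stores a window of $O(n)$ frames does not.

\section{Discussion}\label{sec:disc}
\subsection{Discussion of the assumptions used}
The energy of a frame is comparable to the noise variance of one entry, and the subspace renews itself over about $n/\gamma$ frames. In this scaling the optimal error is a constant that depends on all parameters. For large $s_k$ we have $e_k\approx\sqrt{2\gamma/s_k}$.

Missing entries and outliers act only through the product $p\FI$. Without outliers, $\FI=\sigma^{-2}$. If a fraction $\epsilon$ of the entries carry Gaussian outliers whose variance grows, then $\FI\to(1-\epsilon)\sigma^{-2}$, so such outliers cost the same as missing entries. No bound on their fraction or magnitude is needed.

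\subsection{Comparison with the results for ReProCS}
The results in \cite{LV,NDV,NV} allow small noise, growing rank and highly correlated supports, and they hold at finite $n$. Ours do not replace them. We require i.i.d.\ supports and fixed $r$. Our algorithms use the model parameters, and their guarantees take $n\to\infty$ before $\tau\to\infty$. In return, the subspace changes at every frame, any positive initial overlap suffices, and the error is exactly optimal. For unlimited memory we determine the threshold but not the optimal error, and we do not treat $\gamma=s^2$.

\section{The Algorithms and Why They Work}\label{sec:alg}
\subsection{Oja's rule on scores}
\begin{algorithm}[h]
\caption{Oja's rule on scores}\label{alg}
Set $O_0=\hat U_0$. For $t=1,2,\dots$, with $q_k=q_k(t/n)$:
\begin{enumerate}
\item Compute $y_t=D_t\varphi(m_t)/\sqrt{p\FI}$, applying $\varphi$ entrywise.
\item Output $\hat\ell_t=\sum_k\frac{\sqrt{p\FI}\,\lambda_kq_k}{1+s_kq_k}\,\hat o_k\hat o_k'y_t$, where $\hat o_k$ is the normalized $k$-th column of $O_{t-1}$.
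\item Set $O_t=O_{t-1}+\frac1ny_ty_t'O_{t-1}H$, where $H=\diag(\eta_k)$ and $\eta_k=\frac{s_k(1-q_k)}{1+s_kq_k}$.
\item On request, output an orthonormal basis $\hat P_t$ of the range of $O_t$.
\end{enumerate}
\end{algorithm}
The vector $y_t$ behaves like a complete frame with unit noise and spike strengths $s_k$. With step size $\eta$, the squared cosine $q$ between a column of $O_t$ and its target evolves as
\begin{equation}\label{step}
\dot q=q\,[\,2\eta s(1-q)-\eta^2(1+sq)-2\gamma\,].
\end{equation}
Maximizing over $\eta$ gives \eqref{ode}.

\subsection{The window algorithm}
Let $r=1$. Cut time into windows of $T=\lfloor Ln\rfloor$ frames. Given an estimate $o$ at the start of a window, relabelled as time $0$, the estimate at its end is
\begin{equation}\label{paths}
o^+_i=\frac1{n^d}\sum \omega(t_1,\dots,t_d)\,o_{i_0}\prod_{j=1}^dy_{t_j,i_{j-1}}y_{t_j,i_j},
\qquad \omega=s^d\prod_{j=0}^d\rho^{|t_{j+1}-t_j|}.
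\end{equation}
Here $t_0=0$ and $t_{d+1}=T$. The sum is over distinct frames $t_1,\dots,t_d\in[1,T]$ and distinct rows $i_0,\dots,i_d$ with $i_d=i$. The constants $L$ and $d$ are chosen in Section \ref{sec:batch}. The algorithm starts from $\hat U_0$ and outputs its latest estimate, normalized.

Expanding Oja's rule gives a similar sum, but only over increasing times. The two thresholds are $s^2\int_0^\infty e^{-2\gamma\tau}d\tau=1$ and $s^2\int_{-\infty}^\infty e^{-2\gamma|\tau|}d\tau=1$. This is the source of the factor two.

\subsection{Key Insight for the Proof}
Take a block of $\delta n$ frames with score matrix $Y$. Given the whole block, the posterior of a column of $U$ is nearly Gaussian, and a sample from it can be written as
\[
\bar u+c_1g+c_2Yh/\sqrt n ,
\]
where $g,h$ are fresh standard Gaussian vectors. We give $\bar u$ to the algorithm, which costs only $O(n\log n)$ bits. An algorithm that remembers $Y$ knows that the last term lies in a subspace of dimension $\delta n$. But given only $o(n^2)$ bits, $Y$ can be coupled to an independent matrix that differs in a vanishing fraction of its entries. The last term then looks like isotropic noise. So the posterior is again an isotropic Gaussian, and its variance has taken one Euler step of \eqref{ode}.

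\subsection{Proof Outline}
Lemma \ref{block} makes this precise. Its hypothesis is closeness to a Gaussian in relative score, while its conclusion is closeness in $W_2$. Lemma \ref{gap} restores the stronger property by using the drift over a much shorter interval. We alternate the two and then apply Lemma \ref{final}.

\section{Preliminaries and Three Simple Lemmas}\label{sec:pre}
\begin{fact}\label{facts}
We use the following standard results.
\begin{enumerate}
\item[(a)] If $\mu$ is Gaussian with covariance at most $cI$, then $W_2^2(\nu,\mu)\le2c\,\KL(\nu\|\mu)\le c^2J(\nu\|\mu)$ \cite{BGL}.
\item[(b)] If $\mu$ is a product law on $N$ coordinates, then $\nu$ and $\mu$ have a coupling under which the expected number of differing coordinates is at most $\sqrt{N\KL(\nu\|\mu)/2}$ \cite{Marton}.
\item[(c)] If $K\succeq0$, then $\|K\circ A\|\le\max_tK_{tt}\,\|A\|$ \cite{HJ}.
\item[(d)] If $Y$ is $n\times\alpha$, $\alpha\le n$, with i.i.d.\ centered sub-Gaussian entries of variance one, then $\|Y'Y/n-I\|\le C\sqrt{\alpha/n}$ with probability at least $1-2e^{-\alpha}$ \cite{Ver}.
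\item[(e)] If a parameter has a Gaussian prior with covariance $K$, and the data have constant Fisher information matrix $\mathcal J$, then the error matrix of any estimator is at least $(K^{-1}+\mathcal J)^{-1}\succeq K-K\mathcal JK$ (van Trees \cite{GL}).
\item[(f)] Let $\F_h$ be generated by $\F$ and $\sqrt h\,X$ plus standard Gaussian noise. Then $\frac d{dh}\E\tr\Cov(X|\F_h)=-\E\|\Cov(X|\F_h)\|_F^2$ \cite{PP}. Hence, for any $h_1>0$, some $h\le h_1$ has $\E\|\Cov(X|\F_h)\|_F^2\le\E\|X\|^2/h_1$.
\end{enumerate}
\end{fact}

Adding outliers and deleting entries cannot increase $\KL$ or total variation. In particular, frames with signals $\ell$ and $\tilde\ell$ are within $\KL$ distance $\|\ell-\tilde\ell\|^2/2\sigma^2$. Also, if two joint laws of a target and data are $o(1)$ apart in total variation, and the target has bounded fourth moment under both, then their minimum mean squared errors differ by $o(1)$. This follows by clipping the estimator.

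Call the path $(U_t)$ \emph{typical} if, at all times considered, its entries are at most $\log n$ in magnitude and $\|U_t'U_{t'}/n-\rho^{|t-t'|}I\|\le n^{-1/3}$. Over $O(n)$ frames this has probability $1-o(1)$. Define
\[
S=\diag(s_k),\quad b_t=\sqrt{p\FI}\,a_t\sim\N(0,S),\quad \theta_t=\frac{U_tb_t}{\sqrt n},\quad
y_t^\circ=\frac{D_t\varphi(x_t+w_t)}{\sqrt{p\FI}},\quad \varepsilon_t=y_t-y_t^\circ-\theta_t .
\]

\begin{lem}\label{score}
The entries $y^\circ_{ti}$ are i.i.d., centered, sub-Gaussian, of variance one, and independent of $(U,b)$. Given $(U,b)$, the pairs $(y^\circ_{ti},\varepsilon_{ti})$ are independent, and for each $j\ge1$,
\[
|\E\varepsilon_{ti}|\le C\theta_{ti}^2(1+|\theta_{ti}|)^3,\qquad
\|\varepsilon_{ti}\|_{L^j}\le C_j|\theta_{ti}|(1+|\theta_{ti}|)^4 .
\]
The derivative of the log-likelihood in $\theta_{ti}$, at the true value, is $y^\circ_{ti}$.
\end{lem}
The proof is in Appendix \ref{app:score}.

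\begin{lem}\label{smooth}
Let $\mu$ be Gaussian, possibly degenerate, and let $\nu$ be any law. Then $J(\nu*\N(0,I)\,\|\,\mu*\N(0,I))\le4W_2^2(\nu,\mu)$.
\end{lem}
\begin{proof}
Add the noise in two halves, producing $Z_1$ and then $Z_2$. By joint convexity, the two laws of $Z_1$ are within $\KL$ distance $W_2^2(\nu,\mu)$. The score of $Z_2$ is $2(\E[Z_1|Z_2]-Z_2)$, so the relative score is twice the difference of the two conditional means. Under $\mu$, the law of $Z_1$ given $Z_2$ is Gaussian with covariance at most $I/2$. By Fact \ref{facts}(a), the squared difference of the means is at most the conditional $\KL$. By the chain rule, this averages to at most $W_2^2(\nu,\mu)$.
\end{proof}

\begin{lem}\label{invisible}
Let $\xi,\tilde\xi$ be conditionally i.i.d.\ vectors given a $\sigma$-field $\mathcal H$, and let $w\sim\N(0,\sigma^2I)$ be independent. If $\|\xi\|=O_P(1)$ and $\ip{\xi}{\tilde\xi}=o_P(1)$, then the expected total variation between the law of $\xi+w$ given $\mathcal H$ and the law of $w$ tends to zero.
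\end{lem}
\begin{proof}
Conditioning on $\|\xi\|\le R$ changes the law by an amount that is small on average for large $R$. After this conditioning, the $\chi^2$ divergence is $\E[e^{\ip{\xi}{\tilde\xi}/\sigma^2}-1\mid\mathcal H]$. It tends to zero in probability by bounded convergence.
\end{proof}

\section{Proof of the Lower Bound in Theorem \ref{main}}\label{sec:pf}
\subsection{Definitions}
Fix an algorithm with $B=o(n^2)$. We extend the probability space as needed to construct couplings. Below, $V=\diag(v_k)$ is deterministic, may depend on $n$, and satisfies $0\preceq V\preceq I$.

\begin{definition}\label{state}
Let $\F$ be a $\sigma$-field that contains $\mathcal S_t$, $\hat U_0$ and the seed, and is such that $(\F,U_t)$ is independent of all variables $G,a,x,w,D$ drawn after time $t$.
\begin{enumerate}
\item $\F$ is a \emph{$V$-state} at time $t$ if there are an $\F$-measurable $M$ and a standard Gaussian $\Xi$ independent of $\F$ with
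\begin{equation}\label{dec}
\|U_t-M-\Xi V^{1/2}\|_F^2=o_P(n).
\end{equation}
\item $\F$ is a \emph{smooth $V$-state} if $V\succ0$ and $J(\mathrm{law}(U_t|\F)\,\|\,\N(M,V))=o_P(n)$ for an $\F$-measurable $M$.
\end{enumerate}
\end{definition}
In a $V$-state, $U_t'U_t/n\to I$ and the independence of $\Xi$ give
\begin{equation}\label{gram}
M'M/n=I-V+o_P(1).
\end{equation}
We may therefore replace $M$ by zero whenever $\|M\|_F^2>2rn$. By uniform integrability, \eqref{dec} then holds in expectation.

\subsection{Three Main Lemmas}
Let $\delta>0$ be small and fixed. The constants in $O(\cdot)$ do not depend on $\delta$ or $V$.

\begin{lem}[Drift smooths the posterior]\label{gap}
A $V$-state at time $t$ can be enlarged to a smooth $\tilde V$-state at time $t+\lceil\delta^2n\rceil$, with $\tilde V=V+O(\delta^2)$.
\end{lem}

\begin{lem}[One block]\label{block}
Let $\alpha=(\delta+O(\delta^2))n$. A smooth $V$-state at time $t$ can be enlarged to a $V^+$-state at time $t+\alpha$, with
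\[
1-v_k^+=(1-v_k)+\delta F_k(1-v_k)+O(\delta^{3/2}).
\]
\end{lem}

\begin{lem}[Errors in a state]\label{final}
If there is a $V$-state at time $t$ and $q_k=1-v_k$, then $\SE_t\ge\mathcal E_{\rm sub}(q)-o_P(1)$ and $\E\|\hat\ell_{t+1}-\ell_{t+1}\|^2\ge\mathcal E_{\rm fr}(q)-o(1)$.
\end{lem}

\subsection{Proof of Theorem \ref{main}, part 1, and of Corollary \ref{cor}}
At time zero, $\hat U_0$ and the seed generate a $(1-q_0)I$-state. Take $\delta=\tau/j$ for a large integer $j$. Cut the frames up to time $t$, or $t-1$ for the frame error, into $j$ nearly equal intervals. On each interval apply Lemma \ref{gap} and then Lemma \ref{block}. The numbers $1-v_k$ follow the Euler scheme for \eqref{ode} with error $O(\delta^{3/2})$ per step. Since $F_k$ is Lipschitz on $[0,1]$, they end within $C_\tau\sqrt\delta$ of $q_k(\tau)$. Apply Lemma \ref{final}, let $n\to\infty$, and then let $\delta\to0$.

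For the corollary, $F_k(q)/q$ is strictly decreasing on $(0,1]$. So $q_k(\tau)$ converges to the root of $s_k^2(1-q)^2=2\gamma(1+s_kq)$ in $(0,1)$ if there is one, and to zero otherwise. This limit is $1-e_k$. For a late time $t$, the whole history up to time $t-\lfloor\tau n\rfloor$, including the matrices $U$, is a $0$-state. Run the argument above from there with $q_0=1$, and let $\tau\to\infty$. \qed

\section{Proofs of Lemmas \ref{gap}, \ref{block} and \ref{final}}\label{sec:lems}
In the first two proofs we relabel time so that the given state $\F$ is at time zero.

\subsection{Proof of Lemma \ref{gap}}
Let $\beta=\lceil\delta^2n\rceil$. Reveal $a_t,x_t,D_t$ and $\bar m_t=\ell_t+w_t$ for $1\le t\le\beta$. Together with $\F$, these determine $\mathcal S_\beta$. We work on the event $\sum_t\|a_t\|^2\le C\delta^2n$, which has probability $1-o(1)$, and condition on $\F$ and $(a,x,D)$. For each row $i$, the vector
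\[
\zeta_i=(\bar m_{1,i},\dots,\bar m_{\beta,i},U_{\beta,i})
\]
equals $AU_{0,i}+\N(0,\Sigma)$. The noises are independent over $i$, and $A,\Sigma$ depend only on $a$.

\emph{The Gaussian reference.} If $U_0$ had law exactly $\N(M,V)$, then $U_\beta$ given $\bar m$ would have a law $\N(M_1,V_1)$. Before conditioning on $\bar m$, its row covariance is $W=\rho^{2\beta}V+(1-\rho^{2\beta})I$. Its cross-covariance with each $U_t$ is diagonal and lies between $0$ and $W$. The covariance of $(\bar m_{t,i})_t$ is at least $\sigma^2I$. Hence
\[
V_1\succeq W-\frac{\sum_t\|a_t\|^2}{n\sigma^2}\,W^2\succeq(1-C\delta^2)W=:\tilde V .
\]
The matrix $\tilde V$ is diagonal and positive definite, and $\tilde V=V+O(\delta^2)$.

Taking $V=0$ in this bound shows that the block of $\Sigma^{-1}$ belonging to $U_{\beta,i}$ has norm $O(\delta^{-2})$. Next, $A'\Sigma^{-1}A$ is the Fisher information of $\zeta_i$ about $U_{0,i}$. The part from $U_{\beta,i}$ is $O(\delta^{-2})$. The part from $\bar m$ given $U_{\beta,i}$ is at most $\sum_t\|a_t\|^2/(n\sigma^2)$. So $\|A'\Sigma^{-1}A\|=O(\delta^{-2})$.

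\emph{The relative score.} The relative score of the true posterior of $U_\beta$ with respect to $\N(M_1,V_1)$ is the $U_\beta$-component of the relative score of the two laws of $(\zeta_i)_i$. Apply Lemma \ref{smooth} to the whitened vectors $\Sigma^{-1/2}\zeta_i$. By the two bounds above, this component has mean squared norm at most
\[
C\delta^{-4}\,\E W_2^2\big(\mathrm{law}(U_0|\F),\N(M,V)\big)=o(n).
\]
Finally, reveal a Gaussian observation of $U_\beta$ with row precision $\tilde V^{-1}-V_1^{-1}\succeq0$. It multiplies both densities by the same likelihood, so the relative score is unchanged. The reference covariance becomes $\tilde V$. \qed

\subsection{Proof of Lemma \ref{block}}
Let $\mathcal Y=(m_t,D_t)_{t\le\alpha}$ be the block and let $Y=[y_1,\dots,y_\alpha]$. The unknowns are
\[
X=(U_0,G_1,\dots,G_\alpha,b_1,\dots,b_\alpha).
\]

\emph{Step 1: a Gaussian approximation to the posterior.} Let $\mu$ be obtained from the prior in which $U_0\sim\N(M,V)$ by using, in place of the log-likelihood, the quadratic function
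\begin{equation}\label{sur}
\sum_{t=1}^\alpha\Big(\frac{y_t'U_tb_t}{\sqrt n}-\frac{\|b_t\|^2}2-\frac{\tr(U_tSU_t')}{2n}\Big).
\end{equation}
By Lemma \ref{score}, the true log-likelihood has partial derivatives $y_t^\circ b_t'/\sqrt n$ in $U_t$ and $U_t'y_t^\circ/\sqrt n$ in $b_t$. Subtracting those of \eqref{sur} leaves, respectively,
\[
E_t=\frac{U_t(S-b_tb_t')}n-\frac{\varepsilon_tb_t'}{\sqrt n},\qquad
d_t=\Big(I-\frac{U_t'U_t}n\Big)b_t-\frac{U_t'\varepsilon_t}{\sqrt n}.
\]
We bound these under the unconditional true law, in which every $L^j$ norm of $\theta_{ti}$ is $O(n^{-1/2})$. Splitting $\varepsilon_t$ into its conditional mean and a centered part, Lemma \ref{score} gives $\E\|d_t\|^2=O(1/n)$. Given the path $(U_t)$, the $E_t$ are independent, and
\[
\E\|E_t\|_F^2=O(1/n),\qquad \E\big\|\E[E_t\mid U]\big\|_F^2=O(1/n^2).
\]
So every sum $\sum_tc_tE_t$ with deterministic $|c_t|\le1$ has mean squared norm $O(1)$.

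By the chain rule, the discrepancy in the gradient with respect to $U_0$ is such a sum. For each $G_t$ it is such a sum times $\sqrt{1-\rho^2}=O(n^{-1/2})$. The total mean squared discrepancy is therefore $O(1)$. Adding the relative score of the prior of $U_0$, we obtain
\begin{equation}\label{fisher}
J\big(\mathrm{law}(X|\F,\mathcal Y)\,\|\,\mu\big)=o_P(n),
\end{equation}
on the event that $\mu$ is a probability measure.

\emph{Step 2: the structure of $\mu$.} With probability $1-o(1)$,
\begin{equation}\label{good}
\|Y'Y/n-I\|\le C\sqrt\delta .
\end{equation}
Indeed, this holds for $Y^\circ=[y_t^\circ]$ by Fact \ref{facts}(d). Given a typical path, the columns of $Y-Y^\circ$ are independent and their norms have bounded fourth moments. So $\|Y-Y^\circ\|_F^2\le C\delta n$ with probability $1-o(1)$. Assume \eqref{good} from now on.

The measure $\mu$ is a product over the $r$ columns. Fix one, drop its index, and write $u_t\in\R^n$ and $b\in\R^\alpha$ for its variables. Put $q=1-v$. Under the prior, the rows of $(u_t)$ are independent with covariance
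\[
K_0(t,t')=\rho^{|t-t'|}-q\rho^{t+t'}=v+O(\delta).
\]
The last term of \eqref{sur} changes this, on $[1,\alpha]^2$, to $K=K_0-K_0(\frac nsI+K_0)^{-1}K_0$. Since $\|K_0\|\le\alpha$, we get $K(t,t')=K_0(t,t')-s\delta v^2+O(\delta^2)$. In particular,
\begin{equation}\label{K}
K(t,t')=v+O(\delta),\qquad K(\alpha,\alpha)=v+\delta(2\gamma q-sv^2)+O(\delta^2).
\end{equation}
Given $b$, the path is Gaussian with row covariance $K$, and
\begin{equation}\label{ugivenb}
u_\alpha=u^{(0)}+\frac1{\sqrt n}\sum_tK(\alpha,t)\,b_t\,y_t+\sqrt{K(\alpha,\alpha)}\;g,
\end{equation}
where $u^{(0)}$ is $\F$-measurable and $g$ is standard Gaussian. Integrating out the path shows that $b$ is Gaussian with precision
\begin{equation}\label{prec}
(s^{-1}+1)I-K\circ(Y'Y/n)=(s^{-1}+q)I+O(\sqrt\delta).
\end{equation}
The estimate is in operator norm and uses \eqref{good}, \eqref{K} and Fact \ref{facts}(c). So for small $\delta$, $\mu$ is a proper Gaussian law and $b$ has bounded covariance.

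Given $b$, the covariance of $(u_0,G)$ is at most $I$. Its mean is an affine function of $b$ with bounded slope, because the gradient of $\sum_tb_ty_t'u_t/\sqrt n$ in $(u_0,G)$ has squared norm
\[
b'\big[(\rho^{|t-t'|})_{t,t'}\circ(Y'Y/n)\big]b\le2\|b\|^2.
\]
Hence the covariance of $\mu$ is at most $CI$. By \eqref{fisher} and Fact \ref{facts}(a), given $(\F,\mathcal Y)$ we can couple $X$ to a sample $X^*$ from $\mu$ with $\|X-X^*\|^2=o_P(n)$. The matrix $U_\alpha$ is a $1$-Lipschitz function of $X$.

\emph{Step 3: extracting fresh noise.} By \eqref{prec}, the $b$-component of $X^*$ can be written as $b^{(0)}+\sqrt c\,h$, where
\[
c=\frac s{1+sq}-C\sqrt\delta
\]
and $h$ is standard Gaussian, independent of $(\F,\mathcal Y,b^{(0)})$. Substitute this into \eqref{ugivenb} and restore the column index. Up to an error of norm $o_P(\sqrt n)$, column $k$ of $U_\alpha$ equals
\begin{equation}\label{split}
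\bar u_k+\sqrt{K_k(\alpha,\alpha)}\;g_k+\sqrt{\frac{c_k}n}\sum_tK_k(\alpha,t)\,h_{kt}\,y_t .
\end{equation}
Here $(g,h)$ is standard Gaussian and independent of $(\F,\mathcal Y,\bar u)$. If \eqref{good} fails, set $\bar u=0$ and draw $(g,h)$ independently.

All other terms have norm $O_P(\sqrt n)$, so $\bar u$ does too. Let $M^+$ be $\bar u$ with its entries clipped to $[-n,n]$ and rounded to multiples of $1/n$. Then $\|M^+-\bar u\|_F=o_P(1)$. Define $\F^+=\sigma(\F,\mathcal S_\alpha,M^+)$. It does not involve any variable drawn after time $\alpha$, and $(g,h)$ is independent of $(\F^+,\mathcal Y)$.

\emph{Step 4: the memory bound.} Let $Q$ be the law of $\mathcal Y$ when all $\ell_t=0$. It is a product over the $n\alpha$ entries. By the chain rule and convexity,
\begin{align*}
\E\,\KL\big(\mathrm{law}(\mathcal Y|\F^+)\,\|\,Q\big)
&=\E\,\KL\big(\mathrm{law}(\mathcal Y|\F)\,\|\,Q\big)+I(\mathcal Y;\mathcal S_\alpha,M^+\mid\F)\\
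&\le\frac{\alpha\tr\Lambda}{2\sigma^2}+B\log2+nr\log(2n^2+1)=o(n^2).
\end{align*}
This is the only use of the memory constraint.

Apply Fact \ref{facts}(b) conditionally on $\F^+$. It gives a block with law $Q$, independent of $\F^+$, that differs from $\mathcal Y$ in $o(n^2)$ entries on average. We construct it from $(\F^+,\mathcal Y)$ and new randomness, so $(g,h)$ remains independent of everything else in this step. Let $\tilde Y$ be its score matrix. The entries of $Y$ and $\tilde Y$ have bounded fourth moments, so Cauchy--Schwarz gives $\E\|Y-\tilde Y\|_F^2=o(n^2)$. Replacing $Y$ by $\tilde Y$ in \eqref{split} therefore changes it by a vector of mean squared norm at most
\[
C\,\E\|Y-\tilde Y\|_F^2/n=o(n).
\]

After the replacement, the last two terms of \eqref{split} depend only on $(g,h,\tilde Y)$, which is independent of $\F^+$. Given $h$, the rows of the last term are i.i.d. Each equals $\sum_t\tilde y_{ti}\kappa_t$, where $\kappa_t\in\R^r$ has entries $\sqrt{c_k/n}\,K_k(\alpha,t)h_{kt}$. We have $\max_t\|\kappa_t\|=o_P(1)$ and
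\[
\sum_t\kappa_t\kappa_t'=\diag\Big(\frac{c_k}n\sum_tK_k(\alpha,t)^2\Big)+o_P(1).
\]
By the Lindeberg theorem and convergence of second moments, the law of a row is within $o_P(1)$ in $W_2$ of the corresponding Gaussian. Coupling row by row gives \eqref{dec} for $\F^+$ and $M^+$. By \eqref{K}, the new variances are
\[
v^+=K(\alpha,\alpha)+\frac cn\sum_tK(\alpha,t)^2
=v+\delta\Big(2\gamma q-sv^2+\frac{sv^2}{1+sq}\Big)+O(\delta^{3/2}).
\]
The bracket equals $-F(q)$. Since the entries of $U_\alpha$ have variance one, \eqref{dec} forces $v^+\le1+o(1)$, and we may replace $v^+$ by $\min(v^+,1)$. \qed

\subsection{Proof of Lemma \ref{final}}
The matrix $\hat P_t$ is $\F$-measurable, so $\|\hat P_t'\Xi\|_F=O_P(1)$. By \eqref{dec} and \eqref{gram},
\[
\|\hat P_t'P_t\|_F^2=\|\hat P_t'M\|_F^2/n+o_P(1)\le\textstyle\sum_kq_k+o_P(1).
\]
This proves the first bound.

For the second, \eqref{dec} also holds for $U=U_{t+1}$. Drop the time index and let $\mathcal H=\sigma(\F,a,m,D)$. We may take $\hat\ell=\E[\ell\mid\F,m,D]$, which has bounded moments. The information $I(\Xi;m,D\mid\F,a)$ is at most $\tr\Lambda/2\sigma^2$. So Fact \ref{facts}(a) gives $\E\|\E[\Xi|\mathcal H]\|_F^2=O(1)$. Thus $\Xi V^{1/2}a/\sqrt n$ is asymptotically orthogonal to the $\mathcal H$-measurable vector $\hat\ell-Ma/\sqrt n$, and
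\[
\E\|\hat\ell-\ell\|^2=\tr(V\Lambda)+\E\|\hat\ell-Ma/\sqrt n\|^2+o(1).
\]
Given $(\F,a)$, the vector $\xi=(U-M)a/\sqrt n$ satisfies the hypotheses of Lemma \ref{invisible}. In bounding the last expectation, we may therefore assume that the frame has signal $Ma/\sqrt n$. Its Fisher information about $a$ is then $p\FI\,M'M/n$. By Fact \ref{facts}(e) and \eqref{gram}, that expectation is at least $\sum_kq_k\lambda_k/(1+s_kq_k)-o(1)$. Adding $\tr(V\Lambda)$ gives $\mathcal E_{\rm fr}(q)$. \qed

\section{Proof of Theorem \ref{batch}}\label{sec:batch}
Here $U_t=u_t$ is a vector and $b_t$ is a scalar.

\subsection{Tracking is possible when $\gamma<s^2$}
Let $\mathcal K$ be the positive semidefinite integral operator on $[0,L]$ with kernel $e^{-2\gamma|\tau-\tau'|}$. As $L\to\infty$, $\kappa:=\ip1{\mathcal K1}/L\to1/\gamma$. Fix $L$ with $s^2\kappa>1$. By Jensen's inequality, the weights in \eqref{paths} satisfy
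\[
A:=\lim_nn^{-d}\sum\omega^2\ge s^{2d}e^{-4\gamma L}\ip1{\mathcal K^{d-1}1}\ge s^{2d}e^{-4\gamma L}L\kappa^{d-1}.
\]
Fix $d$ with $A\ge4$. Constants may now depend on $L$ and $d$.

Say that $o$ has \emph{type} $(x,N)$ if $\ip o{u_0}/n\to x>0$ in probability and $\limsup\E[\|o\|^2\mathbf 1_{\mathcal G}]/n\le N$. Here $\mathcal G$ is some event of probability $1-o(1)$ determined by time zero. We claim that $o^+$ then has a type $(Ax,N^+)$ at time $T$, with
\begin{equation}\label{type}
\sqrt{N^+}\le\sqrt{AN}+Cx .
\end{equation}

Condition on the past and on $(u_t,b_t)_{t\le T}$. With probability $1-o(1)$, the path is typical, $\max_t|b_t|\le\log n$, $\sum_tb_t^2\le Cn$, and $\ip o{u_t}/n=x\rho^t+o(1)$ uniformly in $t$. Work on this event. Let $\tilde O$ hide powers of $\log n$, and put $\nu=1+\|o\|^2/n$. By Lemma \ref{score}, the $y_{ti}$ are independent, with means $\theta_{ti}+\tilde O(1/n)=\tilde O(n^{-1/2})$ and variances $1+o(1)$.

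A term of \eqref{paths} is a path $i_0,t_1,i_1,\dots,t_d,i_d$ with $2d$ distinct edges. For a set $F$ of edge positions, let $X_F$ be the part of $o^+$ in which the edges of $F$ carry the centered part of $y$ and the others carry its mean. Monomials on different labelled edge sets are orthogonal, and each labelled set arises in $O(1)$ ways.

Let $j$ count the vertices that are endpoints of $F$ or equal to $i_d$. For fixed labels of these vertices, the coefficient is a sum of $O(n^{2d+1-j})$ terms of size $|o_{i_0}|\,\tilde O(n^{-d-(2d-|F|)/2})$. Summing the squares over labels, with Cauchy--Schwarz for the factor $o_{i_0}$, gives
\[
\E\|X_F\|^2/n=\tilde O(\nu\,n^{1+|F|-j}).
\]
Now $j-|F|$ is the number of components of the graph formed by $F$ and the vertex $i_d$. So only final segments $F$ of the path contribute in the limit. There are two cases.
\begin{itemize}
\item If $F$ is the whole path, distinct paths ending at $i$ are orthogonal. Hence $\E\|X_F\|^2\le(A+o(1))\|o\|^2$.
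\item Otherwise, replace the means by $\theta_{ti}=u_{ti}b_t/\sqrt n$ and drop the distinctness conditions on the remaining vertices. The error is $o(\nu)$. Sum over the remaining rows first. The row $i_0$ gives $n(x\rho^{t_1}+o(1))$ and each other row gives $O(n)$. Each remaining frame gives at most $\sum_tb_t^2/n=O(1)$. The vertex where $F$ begins leaves a factor $b_t$ or $u_{ti}$, of bounded mean square. Hence $\E\|X_F\|^2/n\le Cx^2+o(\nu)$.
\end{itemize}
The triangle inequality gives \eqref{type}.

The same count shows that $\ip{X_F}{u_T}/n$ has mean zero and variance $\tilde O(\nu/n)$ for $F\ne\emptyset$. For $F=\emptyset$, summing over the rows gives
\[
\frac{\ip{X_\emptyset}{u_T}}n=\frac x{n^d}\sum_{t_1,\dots,t_d}\omega\prod_{j=0}^d\rho^{|t_{j+1}-t_j|}\prod_{j=1}^db_{t_j}^2+o_P(1).
\]
This tends to $Ax$ by the law of large numbers, which proves the claim.

The initial estimate has type $(q_0,q_0)$. By \eqref{type}, the ratio $z=\sqrt N/x$ satisfies $z^+\le z/2+C$. So it is bounded by a constant $z_*$ over all windows. By Cauchy--Schwarz, the expected squared cosine between $o$ and $u_0$ is at least $z^{-2}-o(1)$. Within the next window it falls by at most a factor $e^{-2\gamma L}$. Take $c=e^{-2\gamma L}z_*^{-2}$. \qed

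\subsection{Tracking is impossible when $\gamma>s^2$}
Let $T=\lfloor\tau n\rfloor$, and give the algorithm $u_0$ and all frames up to $T$. \emph{Side information of strength $h$} is a finite list of observations $\sqrt{h_j}X_j$ plus standard Gaussian noise, with $\sum_jh_j\le h$. Each $X_j$ is either $b=(b_1,\dots,b_T)$ or one of the $u_t$. Let $A_h(t)$ and $B_h(t)$ be the suprema, over such lists, of
\[
\E\big\|\E[u_t\mid\text{data, side}]\big\|^2/n\qquad\text{and}\qquad\E\big(\E[b_t\mid\text{data, side}]\big)^2 .
\]
For fixed $h,h_1>0$ we show that, uniformly in $t$,
\begin{align}
B_h(t)&\le s^2\big(A_{h+h_1}(t)+h\big)+o(1),\label{B}\\
A_h(t)&\le\rho^{2t}+h+\frac1n\sum_{t'}\rho^{2|t-t'|}B_{h+h_1}(t')+o(1).\label{A}
\end{align}

For \eqref{B}, let $\F$ contain all observations except frame $t$ and the side observations of $b_t$. By Fact \ref{facts}(f), add an observation of $u_t$, of strength at most $h_1$, so that $\E\|\Cov(u_t|\F)\|_F^2=O(n)$. Let $M=\E[u_t|\F]$. Then $\E\|M\|^2/n\le A_{h+h_1}(t)$, and $b_t$ is independent of $(\F,u_t)$. Apply Lemma \ref{invisible} to $(u_t-M)a_t/\sqrt n$ given $(\F,a_t)$. It lets us replace $u_t$ by $M$ in frame $t$. The Fisher information about $b_t$ is then at most $\|M\|^2/n+h$, and Fact \ref{facts}(e) gives \eqref{B}.

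For \eqref{A}, fix a row $i$. Let $\F$ contain all observations except those in row $i$ of the frames and of the vectors $u_t$. Add an observation of $b$, of strength at most $h_1$, so that $\E\|\Cov(b|\F)\|_F^2=O(n)$. Let $\hat b=\E[b|\F]$. The path $(u_{ti})_t$ is independent of $(\F,b)$. Given $\F$ and this path, the vector with entries $u_{ti}(b_t-\hat b_t)/\sqrt n$ satisfies Lemma \ref{invisible}. Indeed, its inner product with a conditionally independent copy has second moment at most $3\E\|\Cov(b|\F)\|_F^2/n^2$. So we may replace $b$ by $\hat b$ in row $i$.

The Fisher information about the path is then diagonal, with entries $\hat b_t^2/n$ plus side terms that sum to at most $h$. Given $u_{0i}$, the prior covariance satisfies $K(t,t)=1-\rho^{2t}$ and $0\le K(t,t')\le\rho^{|t-t'|}$. Fact \ref{facts}(e) gives \eqref{A}.

Let $g_j$ be the $(j+1)$-fold convolution of $e^{-2\gamma|\cdot|}$ on $\R$. Then $g_j\le\gamma^{-j}$, and $g_j(\tau)\to0$ as $\tau\to\infty$. Iterating \eqref{B} and \eqref{A} $j_0$ times, and using $A_h\le1$, we get
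\[
A_{h_1}(T)\le\sum_{j<j_0}s^{2j}g_j(\tau)+(s^2/\gamma)^{j_0}+C_{j_0}h_1+o(1).
\]
One more use of Fact \ref{facts}(f), applied to $u_T$, shows that any unit vector $\hat P_T$ computed from the data has $\E\ip{\hat P_T}{u_T}^2/n\le A_{h_1}(T)+o(1)$. Let $n\to\infty$, $h_1\to0$, $\tau\to\infty$ and $j_0\to\infty$, in this order. \qed

\section{Conclusions}\label{sec:conc}
We found the exact optimal errors of online MC and online RPCA for a drifting subspace, over all algorithms with subquadratic memory. Oja's rule on scores attains them. For rank one, quadratic memory exactly doubles the drift speed that can be tolerated. Three questions remain open: the optimal error with $cn^2$ bits as a function of $c$, the correlated supports of \cite{LV}, and ranks that grow with $n$.

\appendices
\section{Proof of Theorem \ref{main}, part 2}\label{app:oja}
Let $X_t=U_t'O_t/n$ and $N_t=O_t'O_t/n$. Both tend to $q_0I$ at $t=0$. Stop the process when the path ceases to be typical or $\|N_t\|$ exceeds a large constant.

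Condition on the past and on $U_t$. For a matrix $Z$ that is then fixed, with $\|Z\|_F=O(\sqrt n)$, Lemma \ref{score} gives
\begin{equation}\label{proj}
Z'y_t/\sqrt n=Z'y_t^\circ/\sqrt n+(Z'U_t/n)\,b_t+o(1)\quad\text{in every }L^j .
\end{equation}
The two terms on the right are independent and centered, have bounded moments, and the first has covariance $Z'Z/n$. Also $\|y_t\|^2/n\to1$ in every $L^j$. It follows that the increments of $(X_t,N_t)$ have second moments $O(n^{-2})$, and that $n$ times their conditional means equal, up to $o(1)$, the right sides of
\[
\dot X=-\gamma X+(I+S)XH,\qquad \dot N=HW+WH+HWH,\qquad W=N+X'SX .
\]
By Doob's and Gronwall's inequalities, $(X_t,N_t)$ converges in probability, uniformly on $[0,\tau]$, to the solution of this system. In particular, the stopping does not occur, with probability $1-o(1)$.

The solution is diagonal, with entries satisfying
\[
\dot x=(\eta(1+s)-\gamma)x,\qquad \dot N=(2\eta+\eta^2)(N+sx^2).
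\]
So $x^2/N$ solves \eqref{step} with initial value $q_0$. For the step sizes of Algorithm \ref{alg}, $q_k(\tau)$ solves the same equation, and hence $x_k^2/N_k=q_k$. The vectors $\hat o_k$ are thus asymptotically orthonormal, and $U_t'\hat o_k/\sqrt n$ tends to $\sqrt{q_k}$ times the $k$-th coordinate vector. This gives $\SE_t\to\mathcal E_{\rm sub}(q(\tau))$ in probability.

By \eqref{proj},
\[
\E(\hat o_k'y_t)^2\to1+s_kq_k,\qquad \E[(\hat o_k'y_t)(\hat o_k'\ell_t)]\to\sqrt{p\FI}\,\lambda_kq_k .
\]
Expanding the square gives $\E\|\hat\ell_t-\ell_t\|^2\to\mathcal E_{\rm fr}(q(\tau))$. Rounding the entries of $O_t$ to multiples of $n^{-3}$, and clipping them to $[-n,n]$, does not affect these limits. So $O(nr\log n)$ bits suffice. \qed

\section{Proof of Lemma \ref{score}}\label{app:score}
Write $z=x+w$ for one entry. Then $\varphi(z)=\E[w|z]/\sigma^2$, which is centered and sub-Gaussian. Integration by parts gives $\E\varphi'(z)=\FI$. The first two derivatives of $\varphi$ are polynomials in the conditional moments of $w$. By Jensen's inequality, $\|\varphi^{(i)}(z)\|_{L^j}\le Cj^{(i+1)/2}$ for $i\le2$.

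The likelihood ratio of $z+\ell$ with respect to $z$ is $\E[e^{\ell w/\sigma^2-\ell^2/2\sigma^2}\mid z]$. Its $L^{1+1/(1+\ell^2)}$ norm is at most $e^{1/2\sigma^2}$. H\"older's inequality, with conjugate exponent $2+\ell^2$, therefore gives
\[
\|\varphi^{(i)}(z+\ell)\|_{L^j}\le C_j(1+|\ell|)^{i+1}.
\]
By Taylor's formula with $\ell=\theta/\sqrt{p\FI}$,
\[
\varepsilon=\theta\Big(\frac{D\varphi'(z)}{p\FI}-1\Big)+R,\qquad \|R\|_{L^j}\le C_j\theta^2(1+|\theta|)^3 .
\]
The first term is centered, which proves both bounds. Finally, the log-likelihood of the entry is $D\log f(m-\theta/\sqrt{p\FI})$. Its derivative at the true $\theta$ is $D\varphi(z)/\sqrt{p\FI}=y^\circ$. \qed

\begin{thebibliography}{99}
\bibitem{LV} B. Lois and N. Vaswani, ``Online matrix completion and online robust PCA,'' arXiv:1503.03525, 2015.
\bibitem{NDV} P. Narayanamurthy, V. Daneshpajooh, and N. Vaswani, ``Provable subspace tracking from missing data and matrix completion,'' arXiv:1810.03051, 2018.
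\bibitem{NV} P. Narayanamurthy and N. Vaswani, ``Fast robust subspace tracking via PCA in sparse data-dependent noise,'' arXiv:2006.08030, 2020.
\bibitem{BW} L. Balzano and S. J. Wright, ``Local convergence of an algorithm for subspace identification from partial data,'' \emph{Found. Comput. Math.}, 2015.
\bibitem{BCL} L. Balzano, Y. Chi, and Y. M. Lu, ``Streaming PCA and subspace tracking: The missing data case,'' \emph{Proc. IEEE}, 2018.
\bibitem{WEL} C. Wang, Y. C. Eldar, and Y. M. Lu, ``Subspace estimation from incomplete observations: A high-dimensional analysis,'' arXiv:1805.06834, 2018.
\bibitem{Oja} E. Oja, ``Simplified neuron model as a principal component analyzer,'' \emph{J. Math. Biol.}, 1982.
\bibitem{KC} O. Kinouchi and N. Caticha, ``Lower bounds on generalization errors for drifting rules,'' \emph{J. Phys. A}, 1993.
\bibitem{VR} C. Van den Broeck and P. Reimann, ``Unsupervised learning by examples: On-line versus off-line,'' \emph{Phys. Rev. Lett.}, 1996.
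\bibitem{LKZ} T. Lesieur, F. Krzakala, and L. Zdeborov\'a, ``MMSE of probabilistic low-rank matrix estimation: Universality with respect to the output channel,'' \emph{Allerton}, 2015.
\bibitem{PWBM} A. Perry, A. S. Wein, A. S. Bandeira, and A. Moitra, ``Optimality and sub-optimality of PCA I: Spiked random matrix models,'' \emph{Ann. Statist.}, 2018.
\bibitem{BJSY} D. Bienstock, M. Jeong, A. Shukla, and S.-Y. Yun, ``Robust streaming PCA,'' \emph{NeurIPS}, 2022.
\bibitem{CMW} M. Celentano, A. Montanari, and Y. Wu, ``The estimation error of general first order methods,'' \emph{COLT}, 2020.
\bibitem{Raz} R. Raz, ``Fast learning requires good memory: A time-space lower bound for parity learning,'' \emph{FOCS}, 2016.
\bibitem{SSV} V. Sharan, A. Sidford, and G. Valiant, ``Memory-sample tradeoffs for linear regression with small error,'' \emph{STOC}, 2019.
\bibitem{DH} R. Dudeja and D. Hsu, ``Statistical-computational trade-offs in tensor PCA and related problems via communication complexity,'' \emph{Ann. Statist.}, 2024.
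\bibitem{Reeves} G. Reeves, ``Information-theoretic limits for the matrix tensor product,'' \emph{IEEE J. Sel. Areas Inf. Theory}, 2020.
\bibitem{GZCMP} A. Ghasemian, P. Zhang, A. Clauset, C. Moore, and L. Peel, ``Detectability thresholds and optimal algorithms for community structure in dynamic networks,'' \emph{Phys. Rev. X}, 2016.
\bibitem{HS} S. B. Hopkins and D. Steurer, ``Efficient Bayesian estimation from few samples: Community detection and related problems,'' \emph{FOCS}, 2017.
\bibitem{BGL} D. Bakry, I. Gentil, and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{Marton} K. Marton, ``A simple proof of the blowing-up lemma,'' \emph{IEEE Trans. Inf. Theory}, 1986.
\bibitem{HJ} R. A. Horn and C. R. Johnson, \emph{Topics in Matrix Analysis}. Cambridge Univ. Press, 1991.
\bibitem{Ver} R. Vershynin, \emph{High-Dimensional Probability}. Cambridge Univ. Press, 2018.
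\bibitem{GL} R. D. Gill and B. Y. Levit, ``Applications of the van Trees inequality: A Bayesian Cram\'er--Rao bound,'' \emph{Bernoulli}, 1995.
\bibitem{PP} M. Payar\'o and D. P. Palomar, ``Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, 2009.
\end{thebibliography}
\end{document}
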